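\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sc}{\mathcal S}
\newcommand{\N}{\mathcal N}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}

\title{Construction of blow-up solutions with arbitrary solitons for the focusing energy-critical wave equation in $\R^3$, $\R^4$ and $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
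\maketitle

\begin{abstract}
For the focusing energy-critical wave equation in dimension $d\in\{3,4,5\}$, we show that any finite family of solitons with distinct velocities can collapse at one point, in finite time, at any rate $t^{-1-\nu}$ with $\nu>0$. The profiles are arbitrary nonzero stationary solutions of finite energy. No symmetry, sign, decay or nondegeneracy is assumed. This gives a converse to sequential soliton resolution at a Type II singularity, for distinct velocities. The solitons are held in place by radiation of small energy, which acts linearly on one direction of the kernel of the linearized operator and quadratically on all the others.
\end{abstract}

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{nlw}
\Box u=f(u),\qquad \Box=\partial_{tt}-\Delta,\quad f(u)=|u|^{p-1}u,\quad p=\frac{d+2}{d-2},\quad d\in\{3,4,5\}.
\end{equation}
Solutions on an interval $I$ are required to satisfy $(u,\partial_tu)\in C(I;\dot H^1\times L^2)$ and $u\in L^p_{\rm loc}(I;L^{2p})$. The scaling $u\mapsto\lambda^{(d-2)/2}u(\lambda t,\lambda x)$ preserves the equation and the $\dot H^1\times L^2$ norm. A blow-up during which this norm stays bounded is of Type II. We place the singularity at $t=x=0$ and approach it from $t>0$.

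Let $\Sigma$ be the set of nonzero $Q\in\dot H^1(\R^d)$ with $-\Delta Q=f(Q)$. It contains the ground state $W=(1+\frac{|x|^2}{d(d-2)})^{-(d-2)/2}$ and sign-changing states of arbitrarily large energy \cite{Di}, which have not been classified. Each $Q\in\Sigma$ and each $|\ell|<1$ give a soliton $Q_\ell(x-\ell t)$, where
\[
Q_\ell(y)=Q\big((I-\ell\otimes\ell)^{-1/2}y\big).
\]
Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved that, along a sequence of times, a Type II singularity is a regular part plus finitely many concentrating solitons. We ask which solitons occur, and at which rates.

For one copy of $W$, the rate $t^{-1-\nu}$ was obtained for $d=3$ by Krieger, Schlag and Tataru \cite{KST} when $\nu>1/2$, and by Krieger and Schlag \cite{KS} when $\nu>0$. Jendrej \cite{Je} treated $d=5$ with $\nu=3$ or $\nu>8$. Our starting point is the theorem of Samuelian \cite{Sa}, which gives $\nu>1$ for $d=4$ and $\nu>3$ for $d=5$. A nearly self-similar rate for $d=4$ is due to Hillairet and Rapha\"el \cite{HR}. Several moving ground states collapsing at one point were constructed by Kadar \cite{Ka} for $d=3$, and two of them by Collot and Li \cite{CL} for $d=4$.

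Less is known about sign-changing profiles. Yuan \cite{Yu} built global multi-solitons from nondegenerate states with suitable decay. Chen, Holmer and Shen used particular sign-changing states to build global solutions of oscillating shape \cite{CHS1,CHS2}, and their paper \cite{CHS3} also contains a concentric Type II blow-up for $d=3$.

Our result puts no condition on the profiles, on their number, or on $\nu>0$.

\begin{theorem}\label{main}
Let $d\in\{3,4,5\}$, $\nu>0$, $\delta>0$ and $\lambda(t)=t^{-1-\nu}$. Let $Q_1,\dots,Q_K\in\Sigma$ be arbitrary, and let $\ell_1,\dots,\ell_K$ be distinct points of the open unit ball. There are $t_0>0$, a solution $u$ of \eqref{nlw} on $(0,t_0]$ and a pair $(\eta_0,\eta_1)$ with $\|(\eta_0,\eta_1)\|_{\dot H^1\times L^2}\le\delta$ such that
\[
(u,\partial_tu)(t)-\sum_{k=1}^K\Big(\lambda(t)^{\frac{d-2}2}Q_{k,\ell_k},\ -\lambda(t)^{\frac d2}\,\ell_k\cdot\nabla Q_{k,\ell_k}\Big)\big(\lambda(t)(x-\ell_kt)\big)\longrightarrow(\eta_0,\eta_1)
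\]
in $\dot H^1\times L^2$ as $t\to0$.
\end{theorem}

Thus $u$ has a Type II singularity exactly at $t=x=0$. The energy of the remainder in $|x|<t$ tends to zero, and the energy of $u$ in $|x|\ge t$ is small. These are the dynamical conclusions of \cite{Sa}, where $K=1$, $\ell_1=0$ and $Q_1=W$. We control the remainder only in the energy space, and do not claim the additional regularity, radial symmetry or positivity obtained there. Solitons with equal velocities, such as concentric bubbles, are not covered.

The proof has two parts: a renormalization step and a fixed-point argument. The main obstacle is the kernel of $-\Delta-f'(Q)$, about which we assume nothing. Section \ref{sec:lin} shows that radiation can balance a force along any kernel direction, provided $Q\sim M|y|^{2-d}$ with $M\neq0$. A radial free wave handles kernel elements with a nonzero $|y|^{2-d}$ term. The quadratic pressure of wave pulses handles the others. To remove the condition $M\ne0$, we let the profile tend to $Q$ very slowly through conformal images that satisfy it. Sections \ref{sec:window}--\ref{sec:slow} build the radiation as a function of the unknown remainder. Section \ref{sec:fix} solves for the remainder in the light cone, and Section \ref{sec:end} extends the solution to all of space.

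Driving a scale by radiation is an idea of \cite{Je,JLR}. Quadratic impulses of wave packets, their description by line integrals of $f''(Q)$ times kernel elements, and the choice of a suitable conformal representative appear in \cite{CHS1}, for one nondegenerate state. Working in the cone and then extending the solution follows \cite{KST,Sa}.

\section{Renormalization Step: Basic idea and free waves}\label{sec:idea}

In the cone $\C=\{|x|<t\}$ we look for a solution
\begin{equation}\label{ansatz}
u=\sum_k\bQ_k+\Gamma+\Phi+\vartheta+w .
\end{equation}
Here the $\bQ_k$ are the concentrating solitons and $w$ is the unknown. The equation for $w$ contains the terms $f'(\bQ_k)w$, which are not perturbative. The corrections $\Gamma,\Phi,\vartheta$ will depend on $w$ and cancel these terms up to a small error. We can then solve for $w$ using only the forward free propagator $\Box^{-1}$.

\begin{notation}
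Put $m=\frac{d-1}2$ and $\D=t\partial_t+x\cdot\nabla$. For $0<\gamma<\frac1{100}$ set
\[
\sigma=\tfrac12+\tfrac\gamma4,\qquad
\alpha=\begin{cases}\frac12+\frac\gamma2,&d=3,\\ 1-\gamma,&d=4,\\ \frac32-\gamma,&d=5,\end{cases}\qquad
\kappa=\nu(\alpha+\tfrac12-\gamma)-(1+\nu)\tfrac{d-2}2 .
\]
Then $\kappa>-\frac{d-2}2$. We fix $\gamma$ so that $\kappa\notin\mathbb Z$. We also fix a smooth cutoff $\chi$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. The measure $d\omega$ on $S^{d-1}$ has mass one, and
\[
H[h](t,x)=\int h(t-x\cdot\omega,\omega)\,d\omega .
\]
This is a free wave. We use the same notation when $h=c(t)$ does not depend on $\omega$.
\end{notation}

The $k$-th \emph{rest frame} has coordinates
\[
t'=\frac{t-\ell_k\cdot x}{\sqrt{1-|\ell_k|^2}},\qquad x'=(I-\ell_k\otimes\ell_k)^{-1/2}(x-\ell_kt).
\]
This change of variables preserves $\Box$, $\Box^{-1}$, $\D$, the cone, and the family of rays from the origin. On $\C$ we have $t'\approx t$. Set $\rho_k=\jb{\lambda(t)(x-\ell_kt)}$ and $\rho=\min_k\rho_k$.

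For $j\ge0$, the \emph{block} $\C_j$ is $\C\cap\{2^{-j-1}<t\le2^{-j}\}$. Put
\[
\tau_j=2^{j\nu},\qquad \varepsilon_j=\tau_j^{-\alpha},\qquad b_j=\tau_j^\gamma\varepsilon_j .
\]
\emph{Estimates on $\C_j$ are stated in rescaled units.} With $\lambda=\lambda(2^{-j})$, coordinates are multiplied by $\lambda$, waves are divided by $\lambda^{(d-2)/2}$, and sources by $\lambda^{(d+2)/2}$. We then write $\tau,\varepsilon,b$ without index. In these units the block has size $\approx\tau$, and a wave of original size $t^\kappa$ has size $\approx b\tau^{-1/2}$. Define, with all norms over $\C_j$,
\begin{align*}
\|w\|_{X_j}&=\|w\|_{L^pL^{2p}}+\|w\|_{L^\infty L^{p+1}}+\|\rho^{-2}(|w|+|\nabla_{t,x}w|)\|_{L^2},\\
\|F\|_{Y_j}&=\inf_{F=F_1+F_2}\big(\|F_1\|_{L^1L^2}+\|\rho^\sigma F_2\|_{L^2}\big).
\end{align*}
The unknown will lie in
\[
\mathcal B=\{w\in H^1_{\rm loc}(\C\cap\{t<1\}):\ \|w\|_{X_j}\le\varepsilon_j\text{ for all }j\ge0\}.
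\]
Implicit constants never depend on $j$ or $w\in\mathcal B$. We write $A\la B$ for $A\ls(2+j)^CB$. A source is \emph{negligible} if its $Y_j$ norm is $o(\varepsilon_j)$ as $j\to\infty$, uniformly on $\mathcal B$.

We use the standard Strichartz and local energy estimate \cite{MS,MT}. If $\Box w=F_1+F_2$ on $\R^{1+d}$, then
\begin{multline}\label{LE}
\|\nabla_{t,x}w\|_{L^\infty L^2}+\|w\|_{L^pL^{2p}}+\|\jb x^{-\sigma}\nabla_{t,x}w\|_{L^2}+\|\jb x^{-1-\sigma}w\|_{L^2}\\
\ls\|\nabla_{t,x}w(0)\|_{L^2}+\|F_1\|_{L^1L^2}+\|\jb x^\sigma F_2\|_{L^2}.
\end{multline}

\begin{lemma}\label{linear}
Let $F$ be supported in $\C\cap\{t\le1\}$, with $\sum_j\|F\|_{Y_j}<\infty$, and let $w=\Box^{-1}F$. Then $(w,\partial_tw)\in C([0,1];\dot H^1\times L^2)$ and
\[
\|w\|_{X_j}+\|\nabla_{t,x}w\|_{L^\infty L^2(t\le2^{-j})}+\|w\|_{L^pL^{2p}(t\le 2^{-j})}\ls\sum_{j'\ge j}\|F\|_{Y_{j'}} .
\]
\end{lemma}

\begin{proof}
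A free wave has comparable energies in all the rest frames. Hence the local energy bounds in \eqref{LE} hold for free waves around each line $x=\ell_kt$, at every scale. By Minkowski's inequality this settles sources in $L^1L^2$. For weighted $L^2$ sources, duality gives the energy bound and the continuity in time. The Christ--Kiselev lemma \cite{CK} gives the $L^pL^{2p}$ bound, since $p>2$. A source in $\C_{j'}$ with $j'>j$ produces a free wave on $\C_j$.

It remains to bound the weighted part of the $X_j$ norm for a source in $\C_j$. Fix thin tubes $|x-\ell_kt|<ct$ at mutual distance $\gtrsim t$. The part of the source outside the tubes is bounded in $L^1L^2$, because $\sigma>\frac12$. For the part in tube $k$, estimate \eqref{LE} in the $k$-th rest frame gives the bound outside the other tubes, where $\rho\approx\rho_k$. Finally, cut the source into $O(1)$ short time intervals. The wave produced by one piece does not reach another tube during its interval, and afterwards it is a free wave of controlled energy.
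\end{proof}

Slowly varying waves will be measured along rays. In the original units, put
\[
\|c\|_\kappa^2=\int_0^\infty t^{-2\kappa}|c(t)|^2\frac{dt}t,\qquad \|\Theta\|_v=\|1_{t\le1}\Theta(t,tv)\|_\kappa\quad(|v|<1).
\]
On the part of the ray $x=tv$ in $\C_j$, the rescaled $L^2_t$ norm of $\Theta$ is $\ls b\|\Theta\|_v$, and $\rho_k\approx\jb{\tau(v-\ell_k)}$.

\begin{lemma}\label{radial}
There is $\theta<\frac12$ such that, if $\|c\|_\kappa\le1$, then $\Theta=H[c]$ satisfies
\[
|\Theta(t,tv)|\ls t^\kappa|v|^{-1/2},\qquad\|\Theta\|_v\ls1,\qquad\|t\nabla_{t,x}\Theta\|_v\ls|v|^{-1}(1-|v|)^{-\theta}.
\]
If $d=5$, then also $\|\D\Theta\|_v\ls|v|^{-1}$. The norms may be taken over all $t>0$.
\end{lemma}

\begin{proof}
Put $\beta=1-|v|\zeta$ and $n(\zeta)=(1-\zeta^2)^{(d-3)/2}1_{|\zeta|<1}$. Then $\Theta(t,tv)=C\int c(t\beta)n(\zeta)\,d\zeta$ and $n\ls\beta^{(d-3)/2}$. The first bound follows from Cauchy--Schwarz, since $\beta^{2\kappa+1}n^2\ls1$. The second follows from $\|c(\beta\,\cdot)\|_\kappa=\beta^\kappa\|c\|_\kappa$.

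For $\partial_t\Theta$ and $\partial_r\Theta$, integrate by parts in $\zeta$. This gives a factor $(t|v|)^{-1}$ and replaces $n$ by the measure $n'$ or $(\zeta n)'$. The integral of $\beta^\kappa$ against their total variation is $\ls(1-|v|)^{-\theta}$, because $\kappa+\frac{d-3}2>-\frac12$. For $\D\Theta$ we obtain the measure $|v|^{-1}(\beta n)'$, and $|(\beta n)'|\ls\beta$ when $d=5$.
\end{proof}

The next lemma will decouple the solitons.

\begin{lemma}\label{interp}
Suppose $\|h_k\|_\kappa+\|th_k'\|_\kappa\le1$ for $1\le k\le K$. There is a free wave $\psi$ on $\C$, linear in $(h_k)$, with $\psi(t,\ell_kt)=h_k(t)$ for all $k$ and, for some $\theta<\frac12$,
\[
|\psi|\ls t^\kappa,\qquad\|\psi\|_v+\|\D\psi\|_v\ls1,\qquad\|t\nabla_{t,x}\psi\|_v\ls(1-|v|)^{-\theta}.
\]
\end{lemma}

\begin{proof}
Let $\beta_k(\omega)=1-\ell_k\cdot\omega$ and $\operatorname{Re}z=\kappa$. We claim that the functions $\beta_k^z$ are linearly independent. Choose a plane on which the $\ell_k$ have distinct projections, with polar coordinates $(r_k,\phi_k)$. On its unit circle $\beta_k^z=(1-r_k\cos(\phi-\phi_k))^z$. If $r_k\ne0$, this function branches at $\phi_k+i\operatorname{arcosh}(1/r_k)$, since $z\notin\mathbb Z$, while the others are regular there. At most one $r_k$ vanishes, so the claim follows.

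Hence the Gram matrix $B_{kk'}(z)=\int\beta_k^z\overline{\beta_{k'}^z}\,d\omega$ is invertible. Its diagonal is constant on $\operatorname{Re}z=\kappa$. Its other entries tend to zero as $|\operatorname{Im}z|\to\infty$, because the phase $\log(\beta_k/\beta_{k'})$ is analytic and nonconstant. So $B^{-1}$ is bounded on this line.

Write $h_k(t)=\int t^z\tilde h_k(z)\,d\operatorname{Im}z$ and put
\[
h(t,\omega)=\operatorname{Re}\int t^z\sum_k(B^{-1}\tilde h)_k(z)\,\overline{\beta_k(\omega)^z}\,d\operatorname{Im}z,\qquad\psi=H[h].
\]
Then $\psi$ has the required traces. By Plancherel, $\|h(\cdot,\omega)\|_\kappa+\|t\partial_th(\cdot,\omega)\|_\kappa\ls1$ uniformly in $\omega$, and hence $|h|\ls t^\kappa$. The estimates follow from $\int(1-v\cdot\omega)^\kappa d\omega\ls1$ and $\int(1-v\cdot\omega)^{\kappa-1}d\omega\ls(1-|v|)^{-\theta}$.
\end{proof}

\section{The linearized operator}\label{sec:lin}

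In this section and the next, the soliton is at rest and has scale one. The variables are $(s,y)$.

\subsection{Stationary states}

The Kelvin transform $Q^*(z)=|z|^{2-d}Q(z/|z|^2)$ is an isometry of $\dot H^1$ that preserves $\Sigma$, and $\Sigma\subset C^3(\R^d)$; see \cite{DKM}. Put
\[
M(Q)=Q^*(0)=\lim_{|y|\to\infty}|y|^{d-2}Q(y).
\]
We use the following theorem of Aronszajn and Bers \cite{Ar,Be}. If $Z\not\equiv0$ solves $\Delta Z+VZ=0$ on $\R^d$, with $V$ locally H\"older continuous, then
\begin{equation}\label{bers}
Z(z)=P(z)+o(|z|^l)\quad(z\to0)
\end{equation}
for a nonzero homogeneous harmonic polynomial $P$ of some degree $l\ge0$.

\begin{lemma}\label{path}
For $Q\in\Sigma$ there is a path $Q^a\in\Sigma$, $0\le a\le a_0$, with $Q^0=Q$ and $M(Q^a)\ne0$ for $a>0$. It is $C^3$ in $(a,y)$, and for $i+j\le2$,
\[
|\partial_a^i\nabla^jQ^a|\ls\jb y^{2-d-j},\qquad|\partial_a^i\nabla^j(Q^a-M(Q^a)|y|^{2-d})|\ls|y|^{1-d-j}\quad(|y|\ge1).
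\]
\end{lemma}

\begin{proof}
By \eqref{bers} applied to $Q^*$, there are a unit vector $e$ and $a_0\le\frac12$ with $Q^*(ae)\ne0$ for $0<a\le a_0$. Let $Q^a=(Q^*(\cdot+ae))^*$. With $J=1+2ae\cdot y+a^2|y|^2$,
\[
Q^a(y)=|y|^{2-d}Q^*\big(y/|y|^2+ae\big)=J^{\frac{2-d}2}Q\big((y+a|y|^2e)/J\big).
\]
Use the first formula for $|y|\ge1$, and the second for $|y|\le1$, where $J\ge\frac14$.
\end{proof}

In particular $V=f'(Q^a)$ satisfies $|V|+|\nabla V|\ls\jb y^{-4}$, and $|f''(Q^a)|\ls\jb y^{d-6}$, uniformly in $a$.

\subsection{Pulses}

Hats denote Fourier transforms in $s$, with dual variable $\xi$. The operator $\Box^{-1}$ corresponds to $R(\xi)=(-\Delta-(\xi-i0)^2)^{-1}$. For $d=3,4,5$ its kernel is, respectively,
\[
\frac{e^{-i\xi|z|}}{4\pi|z|},\qquad\frac{i\xi K_1(i\xi|z|)}{4\pi^2|z|},\qquad\frac{(1+i\xi|z|)e^{-i\xi|z|}}{8\pi^2|z|^3},
\]
where $K_1$ is the modified Bessel function. These kernels are $C^1$ in $\xi\in\R$. With $\Xi(z)=|z|^{2-d}+|z|^{-m}$ they satisfy
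\begin{equation}\label{kernel}
\jb z^{-j}|\partial_\xi^jR(\xi;z)|+|\partial_\xi(e^{i\xi|z|}R(\xi;z))|\ls(|\xi|^{-1/2}+|\xi|)\,\Xi(z),\qquad j=0,1,2.
\end{equation}
For real $i,j\ge0$ with $i+j\le\frac52$, we have
\begin{equation}\label{conv}
\int\Xi(y-y')\jb{y-y'}^i\jb{y'}^{j-4-m}dy'\ls\jb y^{i+(j-\frac12)_+-m}.
\end{equation}
Indeed, the region $|y'|<|y|/2$ contributes $\ls\jb y^{i-m}\int_0^{|y|}\jb r^{m-4+j}dr$, its complement contributes $\ls\jb y^{i+j-3}$, and $m\le2$.

\begin{definition}
Let $\Sc$ be the space of real $S(s,y)$ such that $\partial_\xi^j\hat S$ is continuous for $j\le2$ and
\[
\|S\|_\Sc=\max_{j\le2}\sup_{\xi,y}\jb\xi^4\jb y^{4+m-j}|\partial_\xi^j\hat S(\xi,y)|<\infty .
\]
A \emph{wave profile} is a real $h(s,\omega)$ with $\hat h\in C_c^\infty((\R\setminus\{0\})\times S^{d-1})$. For $g=H[h]+\Box^{-1}S$ and $L\ge1$, define the truncations
\[
S^L=\chi(s/L)S,\qquad h^L=\partial_s^4\big(\chi(s/L)\partial_s^{-4}h\big),\qquad g^L=H[h^L]+\Box^{-1}S^L .
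\]
The \emph{size} of $g$ is $\|S\|_\Sc$ plus a fixed, sufficiently high Schwartz seminorm of $\partial_s^{-4}h$.
\end{definition}

\begin{lemma}\label{point}
If $g$ has size at most one, then uniformly in $L\ge1$,
\begin{align}
|g|+|g^L|+\jb y^4|S|&\ls\jb y^{-m}(1+|s|/\jb y)^{-2},\label{P1}\\
|g|+|g^L|&\ls\jb y^{\frac14-m}\jb{|s|-|y|}^{-11/10},\label{P2}\\
|g-g^L|+\jb y^4|S-S^L|&\ls L^{-2}\jb y^{2-m}.\label{P3}
\end{align}
\end{lemma}

\begin{proof}
By stationary phase, the Fourier transform of a smooth density on the sphere, evaluated at $\xi y$, is a sum of $e^{\pm i\xi|y|}$ times symbols of order $-m$ in $\xi|y|$. Both $\hat h$ and $\hat h^L$ are $\xi^4$ times Schwartz functions, uniformly in $L$. Two integrations by parts in $\xi$ give $|H[h]|+|H[h^L]|\ls\jb y^{-m}\jb{|s|-|y|}^{-2}$. Also $|h-h^L|\ls L^{-2}$. This settles the free part.

Now let $g=\Box^{-1}S$. By \eqref{kernel} and \eqref{conv}, $\int|\partial_\xi^j\hat g|\,d\xi\ls\jb y^{j-m}$ for $j\le2$. This gives \eqref{P1}; the bound for $S$ is immediate. Since $\big||y|-|y-y'|\big|\le|y'|$, the splitting used for \eqref{conv} gives
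\[
\int|\partial_\xi(e^{i\xi|y|}\hat g)|\,d\xi\ls\int\Xi(y-y')\jb{y'}^{-3-m}dy'\ls\jb y^{-m}\log(2+|y|).
\]
Thus $|g|\ls\jb y^{-m}\log(2+|y|)\jb{|s|-|y|}^{-1}$. By \eqref{P1}, also $|g|\ls\jb y^{2-m}\jb{|s|-|y|}^{-2}$. The geometric mean with weights $\frac9{10}$ and $\frac1{10}$ gives \eqref{P2}. The same bounds hold for $g^L$, because $\|S^L\|_\Sc\ls1$.

Finally, $S-S^L=L^{-2}\tilde\chi(s/L)s^2S$ with $\tilde\chi(s)=(1-\chi(s))/s^2$. The Fourier transform of $\tilde\chi$ is bounded and rapidly decreasing. Hence that of $S-S^L$ is $\ls L^{-2}\jb\xi^{-4}\jb y^{-2-m}$, and \eqref{conv} gives \eqref{P3}.
\end{proof}

We need two facts from scattering theory \cite{Ag,Kato}. First,
\[
\|\jb y^{-1}R(\xi)\jb y^{-1}\|_{L^2\to L^2}\ls|\xi|^{-1}\qquad(|\xi|\ge1).
\]
Second, if $V$ is real and $O(\jb y^{-4})$, and $\xi\ne0$ is real, then $S=VR(\xi)S$ has no nonzero solution with $\jb yS\in L^2$.

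\begin{lemma}\label{invert}
Let $V=f'(Q^a)$, and let $F\in\Sc$ have $\xi$-support in a compact subset of $\R\setminus\{0\}$. There is $S\in\Sc$ with $S-V\Box^{-1}S=F$. It is bounded in $\Sc$ uniformly in $a$, and $\Box^{-1}S$ is pointwise continuous in $a$.
\end{lemma}

\begin{proof}
Let $E_j=\jb y^{j-4-m}C_b(\R^d)$ and $\mathcal K=VR(\xi)$. Take $\frac12\le j\le\frac94$. By \eqref{conv}, $\mathcal K$ maps the unit ball of $E_j$ to a bounded, locally equicontinuous subset of $E_{j-1/2}$. So it is compact on $E_j$. By \eqref{conv} with $i=\frac14$, it is norm continuous in $(a,\xi)$ for $\xi\neq0$.

The second fact above and the Fredholm alternative show that $(1-\mathcal K)^{-1}$ exists on $E_j$ and is continuous in $(a,\xi)$. It is also locally uniformly bounded on $E_0$, since $(1-\mathcal K)^{-1}=1+\mathcal K(1-\mathcal K)^{-1}$.

Put $\hat S=(1-\mathcal K)^{-1}\hat F$. Difference quotients in $\xi$, taken in $E_{5/4}$ and $E_{9/4}$, give
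\[
(1-\mathcal K)\hat S'=\hat F'+\mathcal K'\hat S,\qquad(1-\mathcal K)\hat S''=\hat F''+2\mathcal K'\hat S'+\mathcal K''\hat S .
\]
By \eqref{conv}, the right-hand sides are bounded in $E_1$ and $E_2$, respectively.
\end{proof}

Given a wave profile $h$, apply Lemma \ref{invert} to $F=VH[h]$. The function $g=H[h]+\Box^{-1}S$ then solves $\Box g=Vg$. We call $g$ a \emph{pulse}, and
\[
\mathcal P[g]=\tfrac12f''(Q^a)g^2
\]
its \emph{pressure}. The next lemma replaces a nondegeneracy assumption.

\begin{lemma}\label{sign}
Let $a>0$. Suppose $0\ne Z\in\dot H^1$ solves $-\Delta Z=VZ$ and $\int VZ=0$. Then $\iint Z\,\mathcal P[g]\,ds\,dy>0$ for some pulse $g$.
\end{lemma}

\begin{proof}
Write $Q=Q^a$ and $M=M(Q)\ne0$. The function $Z^*$ solves $-\Delta Z^*=f'(Q^*)Z^*$, so it is continuous and $|Z|\ls\jb y^{2-d}$. From $Z=R(0)(VZ)$ we get $Z^*(0)=C\int VZ=0$. Thus \eqref{bers} holds for $Z^*$ with $l\ge1$, and
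\[
q:=f''(Q)Z=|y|^{-4-l}\big(f''(M)P(y/|y|)+o(1)\big)\qquad(|y|\to\infty).
\]

\emph{A line on which $q$ has positive integral.} For orthonormal vectors $e,\omega$ and $L\to\infty$,
\[
L^{3+l}\int_\R q(Le+r\omega)\,dr\to f''(M)I(e,\omega),\qquad I(e,\omega)=\int_{-\pi/2}^{\pi/2}\cos^{l+2}\phi\ P(e\cos\phi+\omega\sin\phi)\,d\phi .
\]
On a great circle, $P$ is a combination of the modes $e^{in\phi}$ with $|n|\le l$ and $n\equiv l$ modulo $2$. Rotate $(e,\omega)$ in its plane. The resulting function $I$ is obtained from $P$ by multiplying the $n$-th mode by
\[
\int_{-\pi/2}^{\pi/2}\cos^{l+2}\phi\ e^{in\phi}d\phi=\pi2^{-l-2}\binom{l+2}{(l+2+n)/2}>0 .
\]
Hence $I\not\equiv0$. Its mean over all rotations of $\R^d$ vanishes, because $l\ge1$. So $I$ takes both signs, and $\int q(y_0+r\omega_0)\,dr>0$ for some $y_0,\omega_0$.

\emph{A pulse concentrated near this line.} Let $B\not\equiv0$ be real, smooth and supported close to $\omega_0$. Put
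\[
\psi^0_\xi(y)=\int e^{-i\xi(y-y_0)\cdot\omega}B(\omega)\,d\omega,\qquad\psi_\xi=\psi^0_\xi+R(\xi)(1-\mathcal K)^{-1}V\psi_\xi^0 .
\]
We have $|\psi_\xi^0|\ls(\xi|y-y_0|)^{-m}$. Stationary phase and dominated convergence give, as $\xi\to+\infty$,
\[
\xi^{d-1}\int q|\psi^0_\xi|^2dy\to C\int B(\omega)^2\int_\R q(y_0+r\omega)\,dr\,d\omega>0 .
\]
Also $\xi^{m}\|\jb y^{-2}\psi_\xi^0\|_{L^2}\ls1$. Since $\psi_\xi-\psi_\xi^0=R(\xi)V\psi_\xi$, the resolvent bound gives
\[
\|\jb y^{-2}(\psi_\xi-\psi_\xi^0)\|_{L^2}\ls\xi^{-1}\|\jb y^{-2}\psi_\xi^0\|_{L^2}
\]
for large $\xi$. Therefore $\int q|\psi_\xi|^2>0$ for all large $\xi$.

Choose a nonzero bump function $\chi_1$ supported at such frequencies. There is a pulse with $\hat g=\chi_1(\xi)\psi_\xi$ for $\xi>0$, and Plancherel's theorem finishes the proof.
\end{proof}

\subsection{Density of the available sources}

Let $\Y=L^2(\jb s^2\jb y^{2\sigma}ds\,dy)$. For $S\in\Sc$ and $c\in C_c^\infty(\R)$ put
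\[
\mathcal L(S,c)=V(\Box^{-1}S+H[c])-S .
\]
If $c$ is supported in $[-L,L]$, $L\ge1$, then
\begin{equation}\label{Hc}
|H[c]|\ls L^3\|c\|_\infty\jb y^{-1}(1+|s|/\jb y)^{-2}.
\end{equation}
By \eqref{P1}, the functions $S$, $\mathcal L(S,c)$ and $\mathcal P[g]$ are therefore bounded by multiples of
\begin{equation}\label{envelope}
\jb y^{-5}(1+|s|/\jb y)^{-2}\in\Y .
\end{equation}
Let $\mathcal Z_a$ be the closure of the range of $\mathcal L$ in $\Y$.

\begin{proposition}\label{density}
Let $a>0$. Then $F(\cdot+s_0,\cdot)-F\in\mathcal Z_a$ for all $F\in\Y$ and $s_0\in\R$. Moreover, the sums of an element of $\mathcal Z_a$ and finitely many pressures are dense in $\Y$.
\end{proposition}

\begin{proof}
Suppose $\Psi\in L^2(\jb s^{-2}\jb y^{-2\sigma}ds\,dy)$ annihilates $\mathcal Z_a$. By Lemma \ref{invert}, it annihilates every $F$ with $\hat F\in C_c^\infty((\R\setminus\{0\})\times\R^d)$. So $\Psi$ is polynomial in $s$, and the weight forces $\Psi=Z(y)$.

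Testing against $\mathcal L(S,0)$ with $S\in C_c^\infty$ gives $Z=R(0)(VZ)$. As $VZ\in L^1\cap L^2$, we have $Z\in\dot H^1$ and $-\Delta Z=VZ$. Testing against $\mathcal L(0,c)$ gives $\int VZ=0$.

The first assertion holds because $\Psi$ is independent of $s$. The sums in the second assertion form a convex cone. If it were not dense, the Hahn--Banach theorem would give $\Psi\ne0$ which annihilates $\mathcal Z_a$ and is nonpositive on all pressures. This contradicts Lemma \ref{sign}.
\end{proof}

\section{Renormalization Step: One time window}\label{sec:window}

Fix $\delta_0>0$; its value is chosen in Section \ref{sec:fix}. For a large integer $R_0$, divide $\R\times[-R_0,R_0]^d$ into cubes of side $1/R_0$. Let $\Pi$ replace a function by its mean on each cube, and by zero outside the cubes. By Poincar\'e's inequality and the decay of $V$ and $\nabla V$, we can fix $R_0$ so that, for all $a$,
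\begin{equation}\label{poincare}
\|\jb y^\sigma(1-\Pi)(Vw)\|_{L^2}\le\delta_0\|\jb y^{-2}(|w|+|\nabla_{s,y}w|)\|_{L^2}.
\end{equation}
This holds on each cube, and on any set disjoint from the cubes. For an integer $T\geq1$, let $\mathcal F_T$ be the finite-dimensional space of functions in the range of $\Pi$ that are supported in $-T\le s\le0$.

\begin{proposition}\label{window}
Let $J\subset(0,a_0]$ be compact. There are an integer $N=N(J)$ and constants $C(J,T)$ with the following property. For each $a\in J$ there are pulses $g_1,\dots,g_N$ of size at most $N$ and, for each $T$, a continuous map
\[
\mathcal F_T\ni F\longmapsto(A_1,\dots,A_N,S,c)\in[0,\infty)^N\times\Sc\times C_c^\infty
\]
such that $c$ is supported in $|s|\le C(J,T)$,
\[
A_i^2\le T^{1/2}\|F\|_{L^2},\qquad\|S\|_\Sc+\|c\|_\infty\le C(J,T)\|F\|_{L^2},
\]
and
\begin{equation}\label{balance}
F+\sum_{i=1}^NA_i^2\,\mathcal P[g_i]\big(s+\tfrac{iT}{N+1},y\big)+\mathcal L(S,c)=\sum_{l=0}^{T-1}E_l(s+l,y),\qquad\sum_l\|E_l\|_\Y^2\le\delta_0^2\|F\|_{L^2}^2 .
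\end{equation}
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_I$ be an $L^2$-orthonormal basis of $\mathcal F_1$ together with its negatives. Fix $a\in J$. By Proposition \ref{density}, there are pulses $g_i$, indexed by disjoint finite sets $\mathcal I_1,\dots,\mathcal I_I$, with
\[
\operatorname{dist}_\Y\Big(e_n+\sum_{i\in\mathcal I_n}\mathcal P[g_i],\ \mathcal Z_a\Big)<\delta_0I^{-1/2}\qquad(1\le n\le I).
\]
For fixed wave profiles and fixed $(S,c)$, both $\mathcal P[g_i]$ and $\mathcal L(S,c)$ are continuous in $a$ with values in $\Y$. This follows from Lemma \ref{invert} and the majorant \eqref{envelope}. So the same wave profiles work for nearby $a$. Cover $J$ by finitely many compact intervals of this kind. This fixes $N$, after adding zero pulses if needed.

Now fix $T$. By Proposition \ref{density}, translating the pressures in time does not change the distance above. So for $0\le l<T$ there are $(S_{l,n},c_{l,n})$ such that
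\[
E_{l,n}=e_n+\sum_{i\in\mathcal I_n}\mathcal P[g_i]\big(s-l+\tfrac{iT}{N+1},y\big)+\mathcal L(S_{l,n},c_{l,n})
\]
has norm less than $\delta_0I^{-1/2}$. By a second finite cover, finitely many choices of these pairs serve all $a\in J$.

Taking positive and negative parts of coordinates, write $F=\sum z_{l,n}e_n(s+l,y)$ with $z_{l,n}\ge0$ and $\sum z_{l,n}^2=\|F\|_{L^2}^2$. Put
\[
A_i^2=\sum_lz_{l,n}\quad(i\in\mathcal I_n),\qquad(S,c)=\sum_{l,n}z_{l,n}(S_{l,n},c_{l,n})(\cdot+l),\qquad E_l=\sum_nz_{l,n}E_{l,n}.
\]
Then \eqref{balance} holds, and all the bounds follow from Cauchy--Schwarz.
\end{proof}

The number $N$ does not depend on $T$. By taking long windows we can therefore keep the pulses far apart.

\section{Renormalization Step: Summing the windows}\label{sec:sum}

In this section $k$ is fixed, $(t,x)$ are the coordinates of its rest frame, and $r=|x|$. We drop the index $k$, so that $\rho$ means $\rho_k$. The blocks are still those of the original frame.

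\subsection{The slow parameters}

Choose $\underline a_T\downarrow0$ so slowly that $J_T=[\underline a_T,a_0]$ satisfies $N(J_T)\le\log T$ for all large integers $T$. Next choose a nonincreasing function $T(t)$ with such integer values, tending to infinity as $t\to0$. We take it so slow that $T(t/2)\le T(t)+1$ and, for small $t$,
\begin{equation}\label{slow}
T(t)+C(J_{T(t)},T(t))\le\log(t^{-\nu}).
\end{equation}
Let $a(t)$ be the average of $\underline a_{T(\beta t)}$ against a smooth probability density in $\beta\in[1,2]$. Then $a(t)\in J_{T(t)}$, $a(t)\to0$ and $|ta'|+|t^2a''|\ls1$. Define
\[
\bQ(t,x)=\lambda(t)^{\frac{d-2}2}Q^{a(t)}(\lambda(t)x),\qquad\mathbf V=f'(\bQ).
\]

\subsection{The corrections}

Starting from a small $t_1$, put
\[
\lambda_n=\lambda(t_n),\qquad L_n=t_n\lambda_n,\qquad t_{n+1}=t_n-T(t_n)/\lambda_n .
\]
The $n$-th \emph{window} is $[t_{n+1},t_n]$, with coordinates $(s_n,y_n)=\lambda_n(t-t_n,x)$.

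Let $w\in\mathcal B$. Rescale $w$ to these coordinates, and let $F_n\in\mathcal F_{T(t_n)}$ be the restriction of $\Pi(f'(Q^{a(t_n)})w)$ to the window. Proposition \ref{window}, with $J=J_{T(t_n)}$ and $a=a(t_n)$, provides pulses $g_{n,i}$, amplitudes $A_{n,i}$, a pair $(S_n,c_n)$ and errors $E_{n,l}$. With $N=N(J_{T(t_n)})$ in the $n$-th term, set
\begin{gather*}
G=\sum_{n,i}\lambda_n^{\frac{d-2}2}A_{n,i}\,g_{n,i}^{L_n}\big(s_n+\tfrac{iT(t_n)}{N+1},y_n\big),\\
\Gamma=G+\sum_n\lambda_n^{\frac{d-2}2}(\Box^{-1}S_n^{L_n})(s_n,y_n),\qquad c(t)=\sum_n\lambda_n^{\frac{d-2}2}c_n(s_n).
\end{gather*}

The truncated sources and wave profiles of window $n$, as well as $c_n$, are supported in $t_n/3\le t\le2t_n$. Hence its waves vanish in $\C\cap\{t<t_n/6\}$. On $\C_j$ we have $C_0^{-1}\le2^jt\le C_0$, so windows with $2^jt_n>6C_0$ do not contribute there. We call a remaining window \emph{far} if $2^jt_n<1/(10C_0)$, and \emph{near} otherwise.

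Put $\fa_n=(\log L_n)^{10}\|F_n\|_{L^2}^{1/2}$. By \eqref{slow}, the pulses of window $n$, with their amplitudes and translations, obey \eqref{P1}--\eqref{P3} in $(s_n,y_n)$ with total constant $O(\fa_n)$. The wave $\Box^{-1}S_n$ obeys the same bounds, and $H[c_n]$ obeys \eqref{Hc}, with constant $O(\fa_n^2)$.

Each dyadic group $t_n\approx2^{-j}$ has $O(\tau)$ windows. Since $w\in\mathcal B$, on such a group
\begin{equation}\label{amps}
\sum\|F_n\|_{L^2}^2\ls\varepsilon^2,\qquad\|\fa\|_{\ell^q}\la\tau^{\frac1q-\frac14}\varepsilon^{1/2}\quad(1\le q\le4).
\end{equation}
The first constant does not depend on $\delta_0$. As $\alpha>\frac12$, the sequence $\tau_j^{1/4}\varepsilon_j^{1/2}$ decays geometrically.

We shall also use the following consequence of Cauchy--Schwarz with the weights $\jb s$. If functions $E_i\in\Y$ are rescaled by factors $\approx1$ and centred at times separated by $\gtrsim1$, then their sum $E$ satisfies
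\begin{equation}\label{CS}
\|\jb x^\sigma E\|_{L^2}^2\ls\sum_i\|E_i\|_\Y^2 .
\end{equation}

\begin{lemma}\label{sums}
The following hold on $\C_j$.
\begin{enumerate}
\item The far terms of $\Gamma$, in absolute value, sum to $\la\tau^{-5/4}\varepsilon^{1/2}\rho^{2-m}$.
\item All the terms of $\Gamma$, in absolute value, sum to at most $\rho^{\frac14-m}\fb$, and $|\Gamma-G|\la\varepsilon^{1/2}\rho^{\frac14-m}\fb$. The function $\fb$ has $L^4\cap L^\infty$ norm $\la\varepsilon^{1/2}$ on every segment of $\C_j$ parallel to one of the $K$ soliton lines.
\item $|\Box\Gamma|\la\tau^{3/4}\varepsilon^{1/2}\rho^{-4-m}$, and
\[
\|\rho^\sigma\Box\Gamma\|_{L^2}+\tau^{-1/2}\big\||\nabla_{t,x}\Gamma|+\tau^{-1}|\Gamma|\big\|_{L^2}\la\tau^{1/4}\varepsilon^{1/2}.
\]
\item $|c|\la\varepsilon$ at times comparable to those of the block, and $\|c\|_\kappa\ls1$. The same holds for every subsum of $c$.
\end{enumerate}
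\end{lemma}

\begin{proof}
(1) Write $\lambda=\lambda(2^{-j})$. For a far window $|s_n|\approx\tau\lambda_n/\lambda$, so \eqref{P1} bounds its contribution by
\[
\fa_n(\lambda_n/\lambda)^{-1/2}\tau^{-2}\rho^{2-m}\ls\fa_nL_n^{-1/2}\tau^{-3/2}\rho^{2-m}.
\]
Sum over each dyadic group using \eqref{amps} with $q=1$, and then over the groups.

(2) For near windows, and for far windows when $\lambda r\ge1$, estimate \eqref{P2} gives the claim with
\[
\fb=C\sum_\pm\sum_n\fa_n\jb{\lambda_n(t\pm r-t_n)}^{-11/10}.
\]
Here $t,r$ are in the original units and $n$ runs over near and far windows. Along a timelike line, $t\pm r$ are bi-Lipschitz functions of time. Young's inequality on each group and \eqref{amps} give the norm bound. For far windows and $\lambda r<1$, add to $\fb$ the constant bound from (1). The terms of $\Gamma-G$ carry an extra factor $\fa_n\la\varepsilon^{1/2}$.

(3) Only near windows contribute to $\Box\Gamma$. The pointwise bound follows from \eqref{P1}, and the weighted bound from \eqref{CS}. By \eqref{CS} and \eqref{LE}, the sources of any one group produce a wave with energy norm $\ls\|\fa\|_{\ell^2}$.

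Let $h$ be the sum of the truncated wave profiles of that group, in its own units. Then $\|h\|_{L^2}+\|\partial_t^{-1}h\|_{L^2}\ls\|\fa\|_{\ell^2}$. By Plancherel, the squared energy norm of $H[h]$ is $\ls\iint|\xi|^{3-d}|\hat h|^2d\xi\,d\omega\ls\|\fa\|_{\ell^2}^2$. Sum over the groups and use Hardy's inequality.

(4) Each group has $L^2\cap L^\infty$ norm $\la\varepsilon$ in its own units. Its $\|\cdot\|_\kappa$ norm is therefore $\la\tau^{-\gamma}$, which is summable.
\end{proof}

We can now prove the main cancellation.

\begin{proposition}\label{cancel}
There is $C_1$, independent of $\delta_0$, such that, uniformly on $\mathcal B$ as $j\to\infty$,
\[
\big\|\rho^\sigma\big(\mathbf V(w+\Gamma+H[c])-\Box\Gamma+\tfrac12f''(\bQ)G^2\big)\big\|_{L^2(\C_j)}\le(C_1\delta_0+o(1))\varepsilon .
\]
\end{proposition}

\begin{proof}
All norms in this proof are $\|\rho^\sigma\cdot\|_{L^2(\C_j)}$. Since $\alpha\le\frac32-\gamma$,
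\begin{equation}\label{room}
\tau^{-3/4}\varepsilon^{1/2}\le\tau^{-\gamma/2}\varepsilon .
\end{equation}

\emph{Far windows.} By Lemma \ref{sums}(1), their contribution to $\mathbf V\Gamma$ has norm $\la\tau^{-3/4}\varepsilon^{1/2}$. The terms of $f''(\bQ)G^2$ with a far factor are $\la\tau^{-5/4}\varepsilon^{1/2}\rho^{-11/4}\fb$, of norm $\la\tau^{\sigma-5/4}\varepsilon$. The far part of $H[c]$ vanishes for $r\le t/2$. Elsewhere it is $O(b\tau^{-1/2})$, by Lemma \ref{radial}. Its product with $\mathbf V$ has norm $\ls\tau^{\sigma-3/2}b$. All three norms are $o(\varepsilon)$.

\emph{Products of two different near pulses.} Let $T=T(2^{-j})$. Enumerate the near pulses in time order as $A_ig_i$, with centres $\bar t_i$ in the units of the block. Then
\[
|\bar t_i-\bar t_{i'}|\gtrsim\frac T{\log T}|i-i'|,\qquad\|A\|_{\ell^4}^2\ls(T\log T)^{1/2}\varepsilon .
\]
In each product, apply \eqref{P1} to the pulse whose centre is farther from $t$, lowering the exponent $2$ to $\frac{11}{10}$. Apply \eqref{P2} to the other pulse. This gives
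\[
|f''(\bQ)|\sum_{i\ne i'}A_iA_{i'}|g_ig_{i'}|\ls\frac{(\log T)^4}{T^{11/10}}\,\rho^{-\frac{73}{20}}\sum_i\jb{|t-\bar t_i|-r}^{-\frac{11}{10}}A_i\sum_{i'\ne i}\frac{A_{i'}}{|i-i'|^{11/10}} .
\]
We have $\rho^{\sigma-73/20}\in L^2(\R^d)$. By Young's inequality the norm is $\ls(\log T)^5T^{-3/5}\varepsilon=o(\varepsilon)$.

\emph{The term $\mathbf Vw$.} By Lemma \ref{path}, for a near window,
\begin{equation}\label{freeze}
|\mathbf V(t)-\mathbf V(t_n)|\ls\frac{|s_n|}\tau\rho^{-4},\qquad|f''(\bQ(t))-f''(\bQ(t_n))|\ls\Big(\frac{|s_n|}\tau\Big)^{1/3}\rho^{d-6}.
\end{equation}
Together with \eqref{poincare}, this shows that $\mathbf Vw$ differs from the sum of the rescaled $F_n$ by at most $(C\delta_0+o(1))\varepsilon$ in norm.

\emph{The remaining terms.} For each near window, collect $F_n$, its linear terms and the squares of its pulses. If we freeze $\bQ$ at $t_n$ and remove the truncations, the terms linear in the pulses vanish, because $\Box g=Vg$. What remains is the left-hand side of \eqref{balance}. By \eqref{CS} and \eqref{amps}, the sum of the errors $E_{n,l}$ has norm at most $C\delta_0\varepsilon$.

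By \eqref{P1}, \eqref{P3}, \eqref{Hc}, \eqref{freeze} and $|s_n|\ls\tau$, freezing and removing the truncations change the contribution of window $n$ by
\[
O\big((\tau^{-1}\fa_n+\tau^{-1/3}\fa_n^2)\,\rho^{-3}\jb{s_n}^{-1}\big).
\]
We have $\|\rho^{\sigma-3}\|_{L^2(r\ls\tau)}\ls\tau^{\gamma/4}$, and Young's inequality in time loses only a logarithm. So these changes have total norm $\la\tau^{\gamma/4}(\tau^{-3/4}\varepsilon^{1/2}+\tau^{-1/3}\varepsilon)$. This is $o(\varepsilon)$ by \eqref{room}.
\end{proof}

\section{Renormalization Step: The slowly varying corrections}\label{sec:slow}

We restore the index $k$ and put $\Gamma=\sum_k\Gamma_k$. In the $k$-th rest frame, define $\varphi_k=H[c_k]+\varphi_k^0$. Here $\varphi_k^0=0$ for $d=4,5$, while for $d=3$
\[
\varphi_k^0=\frac{\mu_k(t+r)+\mu_k(t-r)-2\mu_k(t)}{2r},\qquad\mu_k(t)=M(Q_k^{a_k(t)})\lambda(t)^{-1/2}.
\]
For $d=3$ we have $\Box\varphi_k^0=-\mu_k''/r$, and $\varphi_k^0=0$ at $r=0$. Since $|t^i\mu_k^{(i)}|\ls t^{(1+\nu)/2}$ for $i\le2$,
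\begin{equation}\label{phi0}
|\varphi_k^0|\ls t^{\frac{\nu-1}2},\qquad t|\nabla_{t,x}\varphi_k^0|\ls t^{\frac{\nu-1}2}(1-r/t)^{-(1-\nu)_+/2},\qquad\tfrac{\nu-1}2>\kappa .
\end{equation}

\begin{lemma}\label{tail}
The source $\Box(\bQ_k+\varphi_k)-f(\bQ_k)$ is negligible.
\end{lemma}

\begin{proof}
Use Lemma \ref{path} in the rest frame. For $d=4,5$ the source is $\partial_{tt}\bQ_k=O(\tau^{-2}\rho_k^{2-d})$, of norm $\ls\tau^{1-d/2+\gamma/4}=\tau^{-3\gamma/4}\varepsilon$. For $d=3$ it is $\partial_{tt}(\bQ_k-\mu_k/r)=O(\tau^{-2}r^{-1}\rho_k^{-1})$, of norm $\ls\tau^{-3/2+\gamma/4}$.
\end{proof}

Return to the original frame. On rays bounded away from $\ell_k$, we have $|\bQ_k|+t|\nabla_{t,x}\bQ_k|\ls t^{(\nu-1)(d-2)/2}$, and this exponent exceeds $\kappa$. By Lemma \ref{radial} and \eqref{phi0}, we may therefore apply Lemma \ref{interp} to
\[
h_k(t)=-\chi(t)\sum_{k'\ne k}(\bQ_{k'}+\varphi_{k'})(t,\ell_kt).
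\]
Let $\psi$ be the resulting wave, and put
\[
\Phi=\psi+\sum_k\varphi_k,\qquad\Phi_k=\Phi+\sum_{k'\ne k}\bQ_{k'},\qquad\Theta_k=\Phi_k-H[c_k].
\]
Here $H[c_k]$ is still taken in the $k$-th rest frame. Let $\C^k$ be the part of the cone where $\rho=\rho_k$. The bounds above give
\begin{equation}\label{Phi}
|\Phi|\ls b\rho^{-1/2}\ \text{ on }\C_j,\qquad\|\Phi\|_v\ls1,
\end{equation}
and the same for $\Phi_k$ on $\C^k$. Where $\rho\ls1$ we have used Lemma \ref{sums}(4). Consequently, on $\C_j\cap\C^k$,
\begin{equation}\label{PhiS}
\|\mathbf V_k\Phi_k\|_{Y_j}\ls b,\qquad\|\Phi\|_{L^pL^{2p}}^p+\|\Phi_k\|_{L^pL^{2p}}^p\ls\begin{cases}\tau^{-3/2+6\gamma},&d=3,4,\\ \tau^{-7/6+5\gamma},&d=5.\end{cases}
\end{equation}
For $d=5$ this does not make $f(\Phi)$ negligible, so one more correction is needed. Put $\vartheta=\Box^{-1}(1_\C f(\Phi))$ for $d=5$, and $\vartheta=0$ otherwise.

\begin{lemma}\label{slowlemma}
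The sources $1_{\C^k}\mathbf V_k\Theta_k$ and $\mathbf V_k\vartheta$ are negligible. For $d=5$, $\|\vartheta\|_{X_j}\ls\tau^{-7/6+5\gamma}$.
\end{lemma}

\begin{proof}
By construction $\Theta_k(t,\ell_kt)=0$ for $t\le\frac14$, and $\|t\nabla\Theta_k\|_v\ls1$ for $v$ near $\ell_k$. Also $\|\Theta_k\|_v\ls1$ on $\C^k$. Hence $\|1_{t\le1/4}\Theta_k\|_v\ls|v-\ell_k|$ on $\C^k$. The first source therefore has norm $\ls b\tau^{-1}\|\rho^{\sigma-3}\|_{L^2_x}\ls\tau^{-1+2\gamma}\varepsilon$.

Let $d=5$ and $F=1_\C f(\Phi)$. Since $\D$ is tangent to the boundary of the cone, $\D F=1_\C f'(\Phi)\D\Phi$. Lemmas \ref{radial} and \ref{interp} give $\|\D\Phi\|_v\ls\max_k|v-\ell_k|^{-1}$. With \eqref{Phi}, this yields
\[
\|F\|_{L^2(\C_j)}+\|\D F\|_{L^2(\C_j)}\ls b^{7/3}\tau\,\big\||x|^{-5/3}\big\|_{L^2(|x|\ls\tau)}\ls\tau^{-5/3+5\gamma}.
\]
Dilation invariance gives $\D\vartheta=\Box^{-1}(\D+2)F$. By Lemma \ref{linear}, the $X_j$ and energy norms of $\vartheta$ and $\D\vartheta$ are $\ls\tau^{-7/6+5\gamma}$.

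Substituting $\partial_t=t^{-1}(\D-x\cdot\nabla)$ in $\Box\vartheta=F$, we find on the cone
\[
\Big|\sum_{i,l}\Big(\delta_{il}-\frac{x_ix_l}{t^2}\Big)\partial_i\partial_l\vartheta\Big|\ls|F|+t^{-1}\big(|\nabla_{t,x}\D\vartheta|+|\nabla_{t,x}\vartheta|\big).
\]
The operator on the left is uniformly elliptic on $|x|\le\beta t$ for every $\beta<1$. Fix $\beta>\max|\ell_k|$. The interior $H^2$ estimate on each time slice gives $\|\nabla_x^2\vartheta\|_{L^2(\C_j\cap\{|x|\le\beta t\})}\ls\tau^{-5/3+5\gamma}$.

Now apply Rellich's inequality $\||x|^{-2}g\|_{L^2(\R^5)}\ls\|\Delta g\|_{L^2}$ to a cutoff of $\vartheta$ at scale $t$ around $\ell_kt$. Hardy's inequality controls the cutoff terms and the remaining region. We obtain $\|\rho_k^{-2}\vartheta\|_{L^2(\C_j)}\ls\tau^{-5/3+5\gamma}=o(\varepsilon)$.
\end{proof}

\section{Exact solutions by means of a fixed-point theorem}\label{sec:fix}

For $w\in\mathcal B$, define $u$ by \eqref{ansatz} and put $e[w]=f(u)-\Box(u-w)$. Then $u$ solves \eqref{nlw} exactly when $\Box w=e[w]$.

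\begin{proposition}\label{error}
Uniformly on $\mathcal B$, we have $\|e[w]\|_{Y_j}\le(KC_1\delta_0+o(1))\varepsilon_j$.
\end{proposition}

\begin{proof}
Work on $\C_j\cap\C^k$, where $\rho_{k'}\approx\tau$ for $k'\ne k$. Let $\N(h)=f(\bQ_k+h)-f(\bQ_k)-\mathbf V_kh$. Then $e[w]=e_1+e_2+e_3$, where
\begin{align*}
e_1&=\mathbf V_k(w+\Gamma_k+H[c_k])-\Box\Gamma_k+\tfrac12f''(\bQ_k)G_k^2,\\
e_2&=\mathbf V_k(\Theta_k+\vartheta)+\sum_{k'\ne k}\big(\mathbf V_k\Gamma_{k'}-\Box\Gamma_{k'}-f(\bQ_{k'})\big)-\sum_{k'}\big(\Box(\bQ_{k'}+\varphi_{k'})-f(\bQ_{k'})\big),\\
e_3&=\N(\Gamma+\Phi_k+\vartheta+w)-\tfrac12f''(\bQ_k)G_k^2-\Box\vartheta .
\end{align*}
Proposition \ref{cancel} bounds $e_1$. The first and last terms of $e_2$ are negligible by Lemmas \ref{slowlemma} and \ref{tail}. By Lemmas \ref{sums} and \ref{path}, the three middle terms have norms
\[
\la\tau^{\frac12-m}\varepsilon^{1/2},\qquad\la\tau^{\sigma-\frac94}\varepsilon^{1/2},\qquad\ls\tau^{\sigma-\frac{d+3}2}.
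\]
These are negligible; for the first one we use $\alpha<d-2$.

We treat $e_3$ in three steps. Let $\fb$ now be the sum over all solitons of the functions in Lemma \ref{sums}(2). Then $|\Gamma|\le\rho^{\frac14-m}\fb$, and since $\rho^{\sigma+p(\frac14-m)}\in L^2_x$,
\begin{equation}\label{Gp}
\big\||\Gamma|^p\big\|_{Y_j}\la\varepsilon^{p/2}\le\tau^{-1/5}\varepsilon .
\end{equation}
Also, as $2<p\le5$,
\begin{equation}\label{Nprime}
|\N'(h)|\ls|\bQ_k|^{p-2}|h|+|h|^{p-1}\ls\tau^{-2\gamma}\mathbf V_k+\tau^{6\gamma}|h|^{p-1}.
\end{equation}

\emph{Step 1: removing $\tilde w=\vartheta+w$.} We have $\|\mathbf V_k\tilde w\|_{Y_j}\ls\varepsilon$ and $\|\tilde w\|_{X_j}\ls\tau^{2/5}\varepsilon$. By \eqref{PhiS} and Lemma \ref{slowlemma},
\[
\|\Phi_k\|_{L^pL^{2p}}^{p-1}+\|\tilde w\|_{L^pL^{2p}}^{p-1}\ls\tau^{-3/5}.
\]
Moreover $\rho^\sigma|\Gamma|^{p-1}\la\tau^{-1+\gamma}\rho^{\sigma-7/3}\ls\tau^{-3/5}\rho^{-2}$. Estimate the powers of $\Phi_k$ and $\tilde w$ in $L^1L^2$, and the other terms in weighted $L^2$. By \eqref{Nprime},
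\[
\|\N(\Gamma+\Phi_k+\tilde w)-\N(\Gamma+\Phi_k)\|_{Y_j}\la(\tau^{-2\gamma}+\tau^{6\gamma-1/5})\varepsilon .
\]

\emph{Step 2: removing $\Phi_k$.} For $d=3,4$, estimate \eqref{Nprime} gives
\[
|\N(\Gamma+\Phi_k)-\N(\Gamma)|\ls\tau^{-2\gamma}\mathbf V_k|\Phi_k|+\tau^{6\gamma}(|\Gamma|^p+|\Phi_k|^p).
\]
This is negligible by \eqref{PhiS} and \eqref{Gp}.

For $d=5$, use $|f(A+B)-f(A)-f'(A)B-f(B)|\ls|A||B|^{4/3}$ with $A=\bQ_k+\Gamma$ and $B=\Phi_k$. Together with \eqref{Nprime}, this gives
\[
|\N(\Gamma+\Phi_k)-\N(\Gamma)-f(\Phi_k)|\ls\tau^{-2\gamma}\mathbf V_k|\Phi_k|+\tau^{6\gamma}\big(|\Gamma|^{7/3}+|\Gamma||\Phi_k|^{4/3}\big)+|\bQ_k||\Phi_k|^{4/3}.
\]
By \eqref{Phi}, the two new products satisfy
\begin{align*}
\big\|\Gamma|\Phi_k|^{4/3}\big\|_{Y_j}&\la\tau^{1/4}\varepsilon^{1/2}b^{4/3}\|\rho^{\sigma-29/12}\|_{L^2_x}\ls\tau^{-23/12+4\gamma},\\
\big\|\bQ_k|\Phi_k|^{4/3}\big\|_{Y_j}&\ls b^{4/3}\|\rho^{\sigma-19/6}\|_{L^2_x}\ls b^{4/3}.
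\end{align*}
So the right-hand side is negligible. Furthermore $\Box\vartheta=f(\Phi)$ and $\|\Phi_k-\Phi\|_{L^pL^{2p}}\ls\tau^{-3/2}$. Hence $\|f(\Phi_k)-\Box\vartheta\|_{L^1L^2}\ls\tau^{-3/5-3/2}$, which is negligible too.

\emph{Step 3: the quadratic term.} By Taylor's formula, $\N(\Gamma)-\frac12f''(\bQ_k)\Gamma^2$ is $O(|\Gamma|^p)$ for $d=4,5$. For $d=3$ there is also a term $O(\bQ_k^2|\Gamma|^3)$, of norm $\la\varepsilon^{3/2}$. Finally, Lemma \ref{sums}(2) gives
\[
|\Gamma-G_k|\la\big(\varepsilon^{1/2}+(\rho/\tau)^{1/2}\big)\rho^{\frac14-m}\fb .
\]
Thus $|f''(\bQ_k)(\Gamma^2-G_k^2)|\la(\varepsilon^{1/2}+\tau^{-1/2})\rho^{-4}\fb^2$. This is negligible, because $\|\rho^{-4}\fb^2\|_{Y_j}\la\varepsilon$.
\end{proof}

\begin{proposition}\label{fixed}
There are $j_0$ and $w\in\mathcal B$ such that \eqref{ansatz} solves \eqref{nlw} in $\C\cap\{t<2^{-j_0}\}$, in the sense of distributions.
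\end{proposition}

\begin{proof}
Put $\mathcal Tw=\Box^{-1}(1_{\C\cap\{t\le2^{-j_0}\}}e[w])$. We have $\sum_{j'\ge j}\varepsilon_{j'}\ls\varepsilon_j$. The constant in Lemma \ref{linear} and the constant $C_1$ do not depend on $\delta_0$. Choosing first $\delta_0$ small and then $j_0$ large, we obtain $\mathcal T\mathcal B\subset\mathcal B$.

Give $\mathcal B$ the topology of $L^2$ convergence on each block. It is convex, and it is compact by Rellich's theorem and lower semicontinuity of the norms. By the Schauder--Tychonoff theorem, it suffices to prove that $\mathcal T$ is continuous.

Take a convergent sequence in $\mathcal B$. The data $F_n$ of each window converge, and hence so do its amplitudes and corrections. The proof of Lemma \ref{sums} shows that the sums over dyadic groups have uniformly small tails. Therefore $\Gamma$ and $\Box\Gamma$ converge pointwise and boundedly on each block, and each $c_k$ converges in $\|\cdot\|_\kappa$. By linearity, $\Phi$ converges pointwise and boundedly. By Lemma \ref{linear}, $\vartheta$ converges in each $X_j$.

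So on each block $u$ converges in measure and is bounded in $L^{p+1}$. It follows that $f(u)$, and then $e[w]$, converge in $L^1(\C_j)$. The blocks near $t=0$ contribute uniformly little to $\mathcal Tw$, by Lemma \ref{linear}. Thus $\mathcal Tw$ converges in distributions to the image of the limit. By compactness it converges in $\mathcal B$.
\end{proof}

\section{End of the proof}\label{sec:end}

Let $w$ be the fixed point, and put $\eta^{\rm in}=\Gamma+\Phi+\vartheta+w$ and $F=\Box\eta^{\rm in}$ on $\C\cap\{t<2^{-j_0}\}$. We have $\sum_j\|F\|_{Y_j}<\infty$. This follows from Lemma \ref{sums}(3), \eqref{PhiS} and Proposition \ref{error}, together with $\|\Box\Phi\|_{Y_j}\ls\tau^{-1/2+\gamma/4}$ for $d=3$.

Moreover, in the original units,
\begin{equation}\label{small}
2^j\int_{\C_j}\big(|\nabla_{t,x}\eta^{\rm in}|^2+t^{-2}|\eta^{\rm in}|^2\big)\,dx\,dt\longrightarrow0 .
\end{equation}
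For $\Gamma$ this is Lemma \ref{sums}(3). For $\vartheta$ and $w$ it follows from Lemma \ref{linear} and Hardy's inequality. For $\Phi$, the gradient bounds in Lemmas \ref{radial}, \ref{interp} and \eqref{phi0} are square integrable in $v$. They give a contribution $\ls b^2\tau^{d-3}\to0$.

By \eqref{small}, there are times $t_0\to0$ at which $(\eta^{\rm in},\partial_t\eta^{\rm in})$ extends from $|x|<t_0$ to a pair of norm $o(1)$ in $\dot H^1\times L^2$. We take these times to be Lebesgue points of the Cauchy data.

Let $\chi_2$ be smooth, equal to $1$ on $[0,1]$ and zero beyond $\beta$, where $\beta>1$ and $\beta\max|\ell_k|<1$. Put $\bQ=\chi_2(|x|/t)\sum_k\bQ_k$. Outside the cone and for $t\approx2^{-j}$, we have $|\nabla_{t,x}^i\bQ|\ls\tau^{2-d-i}$ for $i\le2$, in rescaled units. So on $\{|x|\ge t,\ t\le t_0\}$,
\[
\|\Box\bQ\|_{L^1L^2}+\|\bQ\|_{L^pL^{2p}}\ls t_0^{\nu(d-2)/2}.
\]

With the extended data at $t_0$, solve
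\[
\Box\eta=1_\C F+1_{\C^c}\big(f(\bQ+\eta)-\Box\bQ\big)\qquad\text{on }(0,t_0]\times\R^d .
\]
For small $t_0$, Lemma \ref{linear} and \eqref{LE} give a solution by contraction in a small ball of $L^pL^{2p}$. It satisfies $(\eta,\partial_t\eta)\in C([0,t_0];\dot H^1\times L^2)$, with norm at most $\delta$.

In the cone, $\eta$ and $\eta^{\rm in}$ solve the same linear equation with the same data. The local energy inequality, applied after mollification, shows that they agree there. Hence $u=\bQ+\eta$ solves \eqref{nlw} on $(0,t_0]\times\R^d$. Let $(\eta_0,\eta_1)=(\eta,\partial_t\eta)(0)$.

It remains to identify the solitons. On the line $x=\ell_kt$, the rest time is $t\sqrt{1-|\ell_k|^2}$. Let $\lambda_k(t)$ be the value of $\lambda$ at this rest time; it is a constant multiple of $\lambda(t)$. In the variable $y=\lambda_k(t)(x-\ell_kt)$, Lemma \ref{path} and $a_k(t)\to0$ give
\[
\lambda_k(t)^{-d/2}(\partial_t,\nabla_x)\big(\chi_2(|x|/t)\bQ_k\big)\longrightarrow(-\ell_k\cdot\nabla Q_{k,\ell_k},\ \nabla Q_{k,\ell_k})(y)
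\]
pointwise as $t\to0$. The left-hand side is $O(\jb y^{1-d})$, because $|y|\ls t\lambda(t)$ on its support. So the convergence also holds in $L^2$.

This proves Theorem \ref{main} with $\lambda_k$ in place of $\lambda$ in the $k$-th term. Since $\Sigma$ is invariant under scaling, the stated form follows by rescaling each $Q_k$ at the outset. \qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 2 (1975).
\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{Be} L. Bers, Local behavior of solutions of general linear elliptic equations, \emph{Comm. Pure Appl. Math.} 8 (1955).
\bibitem{CHS1} X. Chen, J. Holmer, S. Shen, Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation, arXiv:2611.17243.
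\bibitem{CHS2} X. Chen, J. Holmer, S. Shen, A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation, arXiv:2611.17291.
\bibitem{CHS3} X. Chen, J. Holmer, S. Shen, Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation, arXiv:2611.41699.
\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001).
\bibitem{CL} C. Collot, Z. Li, Type II blowup with collapsing solitons in nonradial interaction for 4D energy-critical wave equation, arXiv:2612.37563.
\bibitem{Di} W. Ding, On a conformally invariant elliptic equation on $\R^n$, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, \emph{Geom. Funct. Anal.} 27 (2017).
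\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, \emph{Ann. Sc. Norm. Super. Pisa} (5) 15 (2016).
\bibitem{HR} M. Hillairet, P. Rapha\"el, Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation, \emph{Anal. PDE} 5 (2012).
\bibitem{Je} J. Jendrej, Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{Ka} I. Kadar, Smooth finite time singularity formation without quantization, arXiv:2603.14985.
\bibitem{Kato} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} 12 (1959).
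\bibitem{KS} J. Krieger, W. Schlag, Full range of blow up exponents for the quintic wave equation in three dimensions, \emph{J. Math. Pures Appl.} 101 (2014).
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation, \emph{Duke Math. J.} 147 (2009).
\bibitem{MS} J. Metcalfe, C. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, \emph{SIAM J. Math. Anal.} 38 (2006).
\bibitem{MT} J. Metcalfe, D. Tataru, Global parametrices and dispersive estimates for variable coefficient wave equations, \emph{Math. Ann.} 353 (2012).
\bibitem{Sa} D. Samuelian, Construction of blow-up solutions for the focusing energy-critical nonlinear wave equation in $\R^4$ and $\R^5$, arXiv:2407.08444.
\bibitem{Yu} X. Yuan, Construction of excited multi-solitons for the 5D energy-critical wave equation, arXiv:2005.11496.
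\end{thebibliography}

\end{document}
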